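# Jenkins–Strebel Differentials of Infinite Area and Harmonic Maps to Trees

Claude

*Autonomous unpublished manuscript*

AMS Classification: 30F30, 30C70, 58E20

**Abstract.** We construct holomorphic quadratic differentials with prescribed heights, or more generally a prescribed vertical lamination, on any hyperbolic Riemann surface, without assuming finite area. Suppose the transverse measure of a unit ball at distance $r$ from a base point is at most $w(r)$. A differential exists if $\int w(r)e^{-r}dr<\infty$, and it is unique in a natural class if $\log w(r)=o(\sqrt r)$. Both growth conditions are sharp. In particular, bounded measured laminations correspond bijectively to bounded holomorphic quadratic differentials.

## §1 Introduction

Jenkins [Je] and Strebel [Str] found holomorphic quadratic differentials that decompose a Riemann surface into flat cylinders. On a closed surface the core curves and the heights of the cylinders can be chosen freely ([Ren], [HM]), and in fact every measured foliation is realized [HM]. Wolf recovered these differentials from harmonic maps to graphs [W1] and to $\mathbb R$-trees [W2]. For open surfaces, Strebel [Str, §22] allowed infinitely many cylinders. The most general result is due to Šarić ([Sa1], [Sa2], [Sa3]; see also [SS]). On any hyperbolic surface, a measured lamination is realized by an integrable differential exactly when it is represented by a partial foliation of finite Dirichlet integral, and that differential is unique.

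These theorems concern finite area. They do not apply, for instance, if we assign height $1$ to every cuff of an infinite pants decomposition whose cuff lengths are bounded above and below. Gupta and Wolf [GW] allow infinite area at poles, and [Sa1] gives a condition for a non-integrable differential to have a bounded lamination. Our aim is to prove existence and uniqueness on all hyperbolic surfaces under growth conditions alone.

The two thresholds turn out to be different. Existence holds for transverse measures growing like $w(r)$ if and only if $\int w(r)e^{-r}dr<\infty$. Uniqueness holds for growth $\exp(o(\sqrt r))$ and fails for growth $\exp(C\sqrt r)$. The bounded case is a Hubbard–Masur theorem for Bers' space of bounded differentials. We do not characterize all realizable laminations, and we do not find the best constant $C$.

We use Wolf's maps to trees. We also use the exhaustion scheme that Benoist and Hulin [BH] applied to the Schoen conjecture (proved by Markovic [Mar]), and that Sidler and Wenger [SW] extended to singular targets. Their estimates are for quasi-isometric embeddings. Our maps collapse whole leaves and may grow exponentially, so a different estimate is needed.

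In outline, the proof runs as follows. We minimize energy on larger and larger compact subsurfaces, with boundary values given by the projection $\pi$ to the dual tree. The depth to which a minimizer enters a branch of the tree is subharmonic, and disjoint branches give functions with disjoint supports. As in the Denjoy–Carleman–Ahlfors theorem, such functions compete for room, so their combined effect is no greater than that of the strongest one. This bounds the distance to $\pi$ by an integral along a single ray, and the minimizers subconverge. For uniqueness we examine points where the distance between two solutions is nearly maximal, an idea of Li and Tam [LT]. The growth condition lets us find such points where the gradient is also small, and the maximum principle rules them out.

Notation is fixed in §2, the main theorem is proved in §3, and the examples showing sharpness are in §4. The appendix proves the distance estimate.

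## §2 Notation and Background

### 2.1 Laminations and Quadratic Differentials

Let $X=\mathbb D/\Gamma$ be a hyperbolic Riemann surface; $\Gamma$ may be trivial. We lift everything to $\mathbb D$, with its metric $\rho|dz|$ of curvature $-1$. Write $D(x,R)$ for a hyperbolic ball and $r(x)$ for the distance to a base point. Outside §4, $C$ denotes absolute constants.

A *measured lamination* is a $\Gamma$-invariant Radon measure $\mu$ on the space of geodesics, supported on pairwise disjoint geodesics. Put
$$m(x)=\mu\{\ell: d(x,\ell)\le1\},\qquad N(x)=\sup_{y}\int_{\ell\cap[x,y]\ne\emptyset}e^{-d(x,\ell)}\,d\mu(\ell).$$
Then
$$m\le CN,\qquad N(x)\le 2e^{d(x,y)}N(y),\qquad N(x)\le C\sum_{j\ge0}e^{-j}\sup_{D(x,j)}m.\tag1$$
The first inequality holds because a leaf meeting $D(x,1)$ meets one of boundedly many fixed rays from $x$. The second holds because a leaf meeting one side of a triangle meets another. For the third, a leaf $\ell$ that meets a ray from $x$ passes within distance $1$ of the point of the ray at distance $d(x,\ell)$.

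For a holomorphic quadratic differential $\Phi$ put $\lambda_\Phi=|\Phi|^{1/2}/\rho$. We call $\mu$ or $\Phi$ *bounded* if $m$ or $\lambda_\Phi$ is bounded. A vertical trajectory is *regular* if it does not run into a zero; all but countably many are regular. In $\mathbb D$, a regular trajectory is a properly embedded line that meets each horizontal arc at most once [Str, §§14, 19].

We say that $\Phi$ *realizes* $\mu$ if two conditions hold. Each regular trajectory has two distinct endpoints on the unit circle. Replacing each by the geodesic with the same endpoints carries the transverse measure $|\operatorname{Re}\sqrt\Phi|$ to $\mu$. The zero differential realizes $\mu=0$.

### 2.2 Trees

Let $\mu\neq0$. Replace each leaf of positive mass by an interval of parallel copies, of length equal to the mass. Call the copies and the remaining leaves *walls*. The distance between two walls is the mass of the walls between them. Identifying walls at distance zero and completing gives the dual tree $T$, a complete separable $\mathbb R$-tree on which $\Gamma$ acts (cf. [MS]). The equivariant map $\pi:\mathbb D\to T$ sends a leaf to its wall (the middle copy, if there are several), and a complementary region to the adjacent walls.

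All but countably many interior points $\tau$ of segments of $T$ are *generic*, in the following sense:

- $\tau$ comes from one wall, with leaf $\ell_\tau$, and from no complementary region;
- $T-\tau$ has two components, corresponding to the sides of $\ell_\tau$;
- $\ell_\tau$ varies continuously at $\tau$.

The map $\tau\mapsto\ell_\tau$ carries length measure to $\mu$.

A *branch* is a component $B$ of $T-\tau$, for any $\tau$; we call $\tau$ its *base*. The distance $u_B$ to $T-B$ is convex. If the base is generic, let $H_B$ be the corresponding closed half-plane. In general, $B$ is an increasing union of branches with generic base, and $H_B$ is the closure of the union of their half-planes. Let $I_B$ be the closed arc at infinity of $H_B$. Note that $\pi(x)\in B$ implies $x\in H_B$.

Our boundary condition on a map $f:\mathbb D\to T$ is:

$(\partial)$ *For each branch $B$, the function $u_B\circ f$ tends to $0$ at every point of the circle outside $I_B$.*

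### 2.3 Energy-Minimizing Maps

A continuous map $f$ from a domain to an $\mathbb R$-tree is a *projection with differential $\Phi$* if
$$d(f(y),f(z))=\Big|\operatorname{Re}\int_y^z\sqrt\Phi\,\Big|$$
near each point where $\Phi\ne0$. If $\Phi\equiv0$, we require $f$ to be constant. For example, using the regular trajectories of $\Phi$ as walls gives a tree $T_\Phi$ and a projection $\mathbb D\to T_\Phi$.

Away from the zeros of $\Phi$, a projection is a harmonic function composed with a geodesic. Hence continuous convex functions of $f$ are subharmonic, and so is $d(f,f')$ for two projections to one tree. For any $\tau$ we have $|\nabla d(f,\tau)|=\lambda_\Phi$ almost everywhere. Caccioppoli's inequality and the mean value inequality for $|\Phi|$ therefore give
$$\lambda_\Phi(x)\le C\sup_{D(x,1)}d(f,\tau).\tag2$$
If projections and their differentials converge locally uniformly, the limit is a projection.

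We use the following known existence theorem. Let $W\subset\mathbb D$ be the preimage of a relatively compact subdomain of $X$ with nonempty smooth boundary. Let $\tilde\pi:\mathbb D\to T$ be equivariant and locally Lipschitz. Then there is an equivariant energy minimizer $f$ that agrees with $\tilde\pi$ off $W$ [KS, §§2.2, 2.4, 2.7]. It is continuous on $\mathbb D$ [Se]. On $W$ its Hopf differential $\Phi=4\langle f_z,f_z\rangle dz^2$ is holomorphic, and $f$ is a projection with differential $\Phi$ ([W2], [DDW]).

### 2.4 Harmonic Measure

Let $H$ be a closed half-plane at distance $R\ge1$ from $z$, and let $z^*$ be the nearest point of the geodesic $\partial H$. Let $\omega^H_z$ be harmonic measure on $\partial H$ in $\mathbb D-H$. We may identify $\mathbb D-H$ with the unit half-disk in the upper half-plane. For $|z|\le1/2$, its Poisson kernel on the semicircle is
$$\tfrac2\pi\operatorname{Im}z\,\sin\theta\,(1+O(|z|)).\tag3$$
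In terms of hyperbolic arclength $s$, this gives
$$d\omega^H_z(y)\le Ce^{-R-2d(y,z^*)}\,ds(y).\tag4$$
In particular, the integral of a function that is $o(e^r)$ tends to $0$ as $R\to\infty$ with $z$ fixed.

Call $u\ge0$ *tame off $H$* if it is subharmonic on $\mathbb D-H$, continuous on the Euclidean closure, and zero on the unit circle there. Then $u(z)\le\int u\,d\omega_z^H$. If moreover $u\le CN$ on $\partial H$, then (1) and (4) give
$$u(z)\le Ce^{-R}N(z^*).\tag5$$

**Lemma 1.** *Let $u\ge0$ be continuous, subharmonic and $o(e^r)$. If $u$ tends to $0$ at all but finitely many points of the circle, then $u=0$.*

*Proof.* Remove small half-planes $H_i$ about the exceptional points. Then $u(z)\le\sum_i\int u\,d\omega_z^{H_i}$, and this tends to $0$ as the $H_i$ shrink. ∎

## §3 Main Result

**Theorem 1.** *Let $X$ be any hyperbolic Riemann surface.*

*(a) Every holomorphic quadratic differential $\Phi$ with $\lambda_\Phi=o(e^r)$ realizes a measured lamination, and*
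$$m(x)\le C\sup_y e^{-d(x,y)}\lambda_\Phi(y).$$

*(b) Every measured lamination with $N=o(e^r)$ is realized by a holomorphic quadratic differential $\Phi$ on $X$ with $\lambda_\Phi\le CN$. The hypothesis holds if $m\le w(r)$, where $w$ is nondecreasing and $\int_0^\infty w(t)e^{-t}dt<\infty$.*

*(c) If $\log^+m=o(\sqrt r)$, then the lamination is realized by exactly one differential with $\lambda_\Phi=o(e^r)$.*

Combining the theorem with (1) gives the following.

**Corollary 1.** *Straightening trajectories is a bijection from the differentials with $\log^+\lambda_\Phi=o(\sqrt r)$ onto the laminations with $\log^+m=o(\sqrt r)$. It restricts to a bijection from bounded differentials onto bounded laminations, with*
$$C^{-1}\sup\lambda_\Phi\le\sup m\le C\sup\lambda_\Phi .$$
*For $0\le\alpha<1$ it maps $\{\lambda_\Phi=O(e^{\alpha r})\}$ onto $\{m=O(e^{\alpha r})\}$.*

**Corollary 2.** *Let $\gamma_j$ be countably many disjoint simple closed geodesics on $X$, and let $h_j>0$. Suppose that $\sum h_j\gamma_j$ satisfies the hypothesis of (b). Then some holomorphic quadratic differential has, for each $j$, a cylinder of height $h_j$ with core homotopic to $\gamma_j$, and these cylinders cover $X$ up to area zero. Under the hypothesis of (c), exactly one such differential has $\lambda_\Phi=o(e^r)$.*

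**Remarks.** 1) Suppose the lengths of the $\gamma_j$ are bounded above. By the collar lemma, boundedly many of their lifts meet any unit ball. So every bounded sequence of heights is realized by a unique bounded Jenkins–Strebel differential. Finite area would require $\sum h_j^2\operatorname{length}(\gamma_j)<\infty$.

2) A unit ball at distance $r$ covers each point of $X$ at most $O(e^r)$ times, so integrable differentials have $\lambda_\Phi=O(e^{r/2})$. Thus all the laminations in Šarić's theorem satisfy the hypothesis of (b).

The analytic input is the following estimate, proved in the appendix.

**Theorem 2.** *Suppose $N=o(e^r)$. Let $f:\mathbb D\to T$ be continuous, satisfy $(\partial)$, and have $d(f,\pi)=o(e^r)$. Suppose that each $u_B\circ f$ is subharmonic outside the closed $1$-neighborhood of $H_B$. Then*
$$d(f,\pi)\le CN.$$
*Moreover, for each $x$, the values $f(x)$ of all such maps lie in a compact subset of $T$.*

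### 3.1 Proof of Theorem 1(a)

For integrable differentials the existence of endpoints is due to Marden and Strebel [MaS]. Our argument is in the spirit of MacLane [Mac].

Let $\Phi\ne0$ and let $f:\mathbb D\to T_\Phi$ be the projection. Let $\gamma$ be a regular trajectory and put $u=d(f,f(\gamma))$. Integrating $\lambda_\Phi$ shows that $u=o(e^r)$.

Suppose that an end of $\gamma$ does not converge. In suitable upper half-plane coordinates, $\gamma$ then has subarcs $\gamma_n$ that cross the strip $|\operatorname{Re}z|<2$ and have maximal heights $\epsilon_n\to0$. Let $|z|<1/2$, with $z$ lower than all of $\gamma_j$, and choose $n$ so that all of $\gamma_n$ is lower than $z$. Consider the component containing $z$ of the unit half-disk minus $\gamma_j\cup\gamma_n$. It is relatively compact in the half-plane. On its boundary $u$ vanishes, except on a part of the semicircle of height at most $\epsilon_j$, where $u=O(1/\sin\theta)$.

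By (3), $u(z)=O(\epsilon_j\operatorname{Im}z)$. Hence $u=o(\operatorname{Im}z)$ as $\operatorname{Im}z\to0$. By (2), the coefficient of $\Phi$ tends to $0$ along a real interval. Reflection gives $\Phi=0$, a contradiction.

If the two ends of $\gamma$ had the same limit, Lemma 1 would apply to the function equal to $u$ inside $\gamma$ and $0$ outside. This again forces $\Phi=0$. So the endpoints exist and are distinct.

To bound $m(x)$, put $x$ at the center of the disk and let $G$ be the supremum in (a). Then $d(f(y),f(x))\le Ge^{d(x,y)}$. Divide the circle into $20$ equal closed arcs. Each geodesic meeting $D(x,1)$ strictly separates some two of them, say $J$ and $J'$. The trajectories separating $J$ from $J'$ are linearly ordered. It therefore suffices to show that each such $\gamma$ has $d(f(x),f(\gamma))\le CG$.

Say $\gamma$ separates $x$ from $J$. Let $u$ equal $d(f,f(\gamma))$ on the side containing $x$, and $0$ on the other side. Then $u$ is tame off the half-plane $H$ whose arc is complementary to $J$. Take $z$ on the radius bisecting $J$, at distance $R$ from $H$. By (4),
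$$u(x)-Ce^RG\le u(z)\le Ce^{-R}(u(x)+G).$$
Fixing $R$ large gives $u(x)\le CG$. ∎

### 3.2 The boundary condition

From now on $\mu\ne0$, since (b) and (c) are trivial otherwise.

**Lemma 2.** *(i) If $\Phi$ realizes $\mu$, there is a projection $f:\mathbb D\to T$ with differential $\Phi$ that satisfies $(\partial)$.*

*(ii) Let $f:\mathbb D\to T$ be a projection satisfying $(\partial)$, with $\lambda_\Phi=o(e^r)$. Then $\Phi$ realizes $\mu$. For all but countably many generic $\tau$, the fiber $f^{-1}(\tau)$ is a single regular trajectory with the endpoints of $\ell_\tau$.*

*Proof.* (i) Send each regular trajectory to the wall given by its geodesic. If there are parallel copies, choose the copy by measuring the trajectories with the same endpoints that lie on one side. This preserves distances, and its image has full measure, so it identifies $T_\Phi$ with $T$.

Let $B$ be a branch whose base is generic and is the image of a trajectory. Then $u_B\circ f$ vanishes on one side of that trajectory, and hence near the points outside $I_B$. Every other $u_B$ is a uniform limit of such functions for smaller branches.

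(ii) Let $\tau$ be generic. For generic $\sigma\ne\tau$, let $B_\sigma$ be the branch at $\sigma$ containing $\tau$. Suppose $f$ missed one of the branches at $\tau$. For $\sigma$ in that branch we would have $u_{B_\sigma}\circ f\ge d(\sigma,\tau)$ everywhere, contrary to $(\partial)$. Hence $\Phi\ne0$ and $f^{-1}(\tau)\ne\emptyset$.

Suppose $\tau$ is not the image of a zero. Then its fiber is a union of regular trajectories. By $(\partial)$, their endpoints lie in every $I_{B_\sigma}$. Letting $\sigma\to\tau$ from both sides, and using (a), we see that each of them joins the two endpoints of $\ell_\tau$. If there were two, Lemma 1 would force $d(f,\tau)=0$ between them, which is impossible.

Finally, $f$ is an isometry on short horizontal arcs. So it identifies the transverse measure with length measure on $T$, and $\Phi$ realizes $\mu$. ∎

### 3.3 Existence on noncompact surfaces

The last sentence of (b) follows from (1). We prove the rest, assuming for now that $X$ is noncompact.

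Triangulate $X$ by triangles of diameter less than $1$. Let $\tilde\pi=\pi$ at the vertices, and extend equivariantly by coning along segments. The map $\tilde\pi$ is locally Lipschitz, and $\tilde\pi(x)$ lies in the convex hull of $\pi(D(x,1))$. Thus $d(\tilde\pi,\pi)\le m$, and $\tilde\pi(x)\notin B$ whenever $d(x,H_B)>1$.

Exhaust $X$ by smoothly bounded, relatively compact domains with preimages $W_n$. Let $f_n$ be the minimizers of §2.3, with differentials $\Phi_n$. We check the hypotheses of Theorem 2.

By equivariance, $d(f_n,\tilde\pi)$ is bounded. Outside the $1$-neighborhood of $H_B$, the function $u=u_B\circ f_n$ is therefore bounded. It vanishes there off $W_n$, and so it is subharmonic there. By compactness there are $L,\kappa>0$, depending on $n$, such that the complement of $W_n$ fills at least a fraction $\kappa$ of each ball of radius $L$. Hence
$$u(y)\le(1-\kappa)\sup_{D(y,L)}u\qquad\text{if }d(y,H_B)>L+1.$$
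Iterating this gives $(\partial)$.

Theorem 2 now yields $d(f_n,\pi)\le CN$. By (1) and (2), $\lambda_{\Phi_n}(x)\le CN(x)$ once $D(x,1)\subset W_n$. The values $f_n(x)$ lie in a compact set. So a subsequence converges locally uniformly to an equivariant projection $f$, whose differential satisfies $\lambda_\Phi\le CN$.

Given $\xi\notin I_B$, take a half-plane $H$ whose complement is a small neighborhood of $\xi$. Then (5) applies to $u_B\circ f_n$, uniformly in $n$. Hence $f$ satisfies $(\partial)$, and by Lemma 2, $\Phi$ realizes $\mu$.

### 3.4 Uniqueness

Suppose $\log^+m=o(\sqrt r)$. By (1), also $\log^+N=o(\sqrt r)$. Let $\Phi$ and $\Phi'$ realize $\mu$, with $\lambda_\Phi$ and $\lambda_{\Phi'}$ both $o(e^r)$. We do not assume that they are $\Gamma$-invariant.

Let $f,f'$ be the projections of Lemma 2. Integrating $\lambda_\Phi$, $\lambda_{\Phi'}$ and $m$ along rays shows that both are within $o(e^r)$ of $\pi$. By Theorem 2 and (2), the functions $d(f,\pi)$, $d(f',\pi)$ and $\lambda_\Phi$ are at most $CN$. It suffices to show that the subharmonic function $v=d(f,f')$ vanishes. Suppose it does not.

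**Step 1: points of large distance and small gradient.** Let $V(t)=\max_{r\le t}v$, so that $\log V(t)=o(\sqrt t)$. Divide $[n^2,2n^2]$ into $n$ intervals of length $n$. On one of them, $\log V$ increases by $o(1)$. For each $n$, rescale the metric of $T$ by the value of $V$ at the top of that interval. We obtain points $x_n$, and numbers $L_n\to\infty$ with $L_n=o(n)$, such that $v(x_n)\to1$ and
$$v\le1,\qquad N\le e^{L_n},\qquad \lambda_\Phi\le e^{L_n}\qquad\text{on }D(x_n,n).$$

Put $\kappa_n=(nL_n)^{-1/2}$ and $\psi=2\log\cosh\frac12d(x_n,\cdot)$. For the hyperbolic Laplacian, $\Delta\psi=1$, and $\Delta\log\lambda_\Phi=-1$ off the zeros. Hence
$$v-\kappa_n(\log\lambda_\Phi+L_n+\psi)$$
is subharmonic on $\{\lambda_\Phi>e^{-L_n}\}\cap D(x_n,n/4)$. If $x_n$ belongs to this set, the value there is at least $1-o(1)$. On the outer circle the values tend to $-\infty$. The maximum is therefore attained where $\lambda_\Phi=e^{-L_n}$. Whether or not $x_n$ belongs to the set, we find $y_n\in D(x_n,n/4)$ with
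$$v(y_n)\to1,\qquad\lambda_\Phi(y_n)\to0.$$

**Step 2: the region between two trajectories.** Choose $\tau$ on $[f(y_n),f'(y_n)]$, within $1/n$ of the midpoint, whose fibers under $f$ and $f'$ are single trajectories. Let $B\ni f(y_n)$ and $B'\ni f'(y_n)$ be the branches at $\tau$. Put $u=u_B\circ f$ and $u'=u_{B'}\circ f'$.

Let $\Omega_n$ be the component containing $y_n$ of the part of the open ball $D(y_n,n/2)$ where $u,u'>0$. It is simply connected and bounded by finitely many analytic arcs. On its closure, $u+u'=v\le1$. We claim that
$$\max(u,u')\ge0.9\quad\text{on }\partial\Omega_n,\tag6$$
off a set whose harmonic measure from $y_n$ is $o(1)$.

Since $v(y_n)\to1$, we have $v\ge0.99$ off such a set. At boundary points inside the ball, $u$ or $u'$ vanishes. On the circle $\partial D(y_n,n/2)$, the points within $n/4$ of $\ell_\tau$ have visual measure $o(1)$. Any other point $z$ of the circle is at distance at least $n/4$ from $H_B$ or from $H_{B'}$, say from $H_B$.

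Take $H\supset H_B$ at distance $n/5$ from $z$, with boundary perpendicular to the shortest path from $z$ to $H_B$. On $\partial H$ we have $u\le d(f,\pi)\le CN$. So (5) gives $u(z)\le Ce^{L_n-n/5}=o(1)$. This proves (6).

**Step 3: four arcs.** Let $\phi_n:\mathbb D\to\Omega_n$ be a Riemann map with $\phi_n(0)=y_n$. Put $g_n=u\circ\phi_n$ and $g_n'=u'\circ\phi_n$. By (2) we may assume that $g_n\to g$, $g_n'\to g'$ and $\phi_n^*\Phi\to\Phi_\infty$ locally uniformly.

The subharmonic function $g+g'\le1$ equals $1$ at $0$, so it is constant. Hence $g$ is harmonic, with $g(0)=1/2$. The Schwarz lemma gives $\Phi_\infty(0)=0$. Since $|\nabla g|\le\lambda_{\Phi_\infty}$, the origin is a critical point of $g$.

We claim that, for some $\epsilon>0$ and all large $n$, there are four simple arcs from $0$, otherwise disjoint and numbered cyclically, such that:

- on the odd arcs $g_n\le\frac12+\epsilon$, and $g_n<\frac12-3\epsilon$ at their ends;
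- on the even arcs $g_n\ge\frac12-\epsilon$, and $g_n>\frac12+3\epsilon$ at their ends.

If $g$ is nonconstant, use arcs of descent and ascent at the critical point.

If $g\equiv1/2$, take $\epsilon=0.1$ and four small disjoint caps about the points $i^j$ of the circle. On the radius to $i^j$, choose $z_j$ in the cap so that the inner boundary of the cap has harmonic measure less than $0.05$ from $z_j$. Let $O$ be the component containing $z_j$ of the part of the cap where $g_n>0.4$.

Suppose $g_n\le0.8$ on $O$. Then $\partial O$ meets the unit circle only in the exceptional set of (6). This gives $g_n(z_j)\le0.45+o(1)$, which is false. So a path in $O$ leads from $z_j$ to a point where $g_n>0.8$. Joined to the radius, it supplies an even arc. The same argument for $g_n'$, together with $g_n\le1-g_n'$, supplies the odd arcs.

**Step 4: contradiction.** Carry the four arcs to $\Omega_n$, where $u=d(f,\tau)$. Choose $\sigma\in[\tau,f(y_n)]$ with
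$$\tfrac12-3\epsilon<d(\sigma,\tau)<\tfrac12-\epsilon$$
whose fiber under $f$ is a single trajectory $\gamma$. The odd arcs meet $\gamma$, and the even arcs miss it.

Follow the odd arcs until they first meet $\gamma$, and join those two points along $\gamma$. This gives a Jordan curve on which $d(f,\tau)\le\frac12+\epsilon$. The even arcs leave $y_n$ on opposite sides of the curve and never return to it. One of them therefore ends inside the curve, at a point where $d(f,\tau)>\frac12+3\epsilon$. This contradicts the maximum principle, so $v=0$ and $\Phi=\Phi'$.

### 3.5 Conclusion of the proof of Theorem 1

If $X$ is compact, then $\mu$ is bounded. Apply §3.3 to the surface $\mathbb D$. By §3.4, the resulting differential agrees with all its translates under $\Gamma$. This completes (b), and (c) follows. ∎

*Proof of Corollary 2.* Let $\Phi$ realize $\sum h_j\gamma_j$, and let $\ell$ be a lift of $\gamma_j$. Consider two trajectories with the endpoints of $\ell$. Every regular trajectory between them has the same endpoints. These trajectories are thus linearly ordered, and no zero lies between them. So the trajectories with the endpoints of $\ell$ fill a flat strip of width $h_j$.

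The stabilizer of $\ell$ preserves their order and measure, and hence fixes each of them. The quotient is the required cylinder. The remaining trajectories have transverse measure zero. Conversely, a differential as in the corollary with $\lambda_\Phi=o(e^r)$ realizes $\sum h_j\gamma_j$ by (a), so (c) applies. ∎

## §4 Sharpness

**Theorem 3.** *(a) Let $w>0$ be nondecreasing, with $\int_0^\infty w(t)e^{-t}dt=\infty$. Then some lamination of $\mathbb D$ with isolated leaves and $m\le w(r)$ is realized by no holomorphic quadratic differential.*

*(b) Some bounded lamination of $\mathbb D$ is realized by infinitely many differentials with $\lambda_\Phi=O(e^r)$.*

*(c) There are a surface $X$, a constant $C$, and distinct differentials $\Phi_\pm$ on $X$ that realize the same lamination, with $\lambda_{\Phi_\pm}$ and $m$ all $O(e^{C\sqrt r})$.*

*Proof of (a).* Work in the upper half-plane, with base point $i$. For $j\ge1$, give the geodesic with endpoints $\pm e^j$ the mass $h_j=w(j-1)/3$. Then $m\le w(r)$, and $T=[0,\infty)$.

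If $\Phi$ realizes this lamination, the projection $f$ of Lemma 2(i) is a nonnegative harmonic function. By $(\partial)$, its lower limit at real points $x$ with $|x|>e^j$ is at least $h_1+\dots+h_j$. The minimum principle gives
$$f(i)\ge\frac2\pi\sum_j h_j\arctan e^{-j}=\infty,$$
which is absurd.

*Proof of (b).* For $c\ge0$, the vertical trajectories of $(1/z-ic)^2dz^2$ are the curves $\log|z|+c\operatorname{Im}z=t$. The curve of level $t$ joins $-e^t$ to $e^t$, whatever $c$ is. For $c=0$ the differential is bounded.

*Proof of (c).* We build a surface with a reflection $\iota$, an even harmonic function $U$, and a much smaller odd harmonic function $s$. All critical points of $U$ will be fixed by $\iota$. The two differentials will come from $U\pm\theta s$.

**Two functions on the disk.** We use products like those of Luecking [Lu]. For $k\ge1$ put
$$c_k=2e^{6\sqrt k-6\sqrt{k-1}},\qquad \beta_k=\frac{e^{\sqrt k}}{\sqrt k},\qquad b_k(z)=\frac{1-c_kz^{2^k}}{1-c_k^{-1}z^{2^k}}.$$
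Then $b_k/c_k$ is a Blaschke product. Its zeros $Z_k$ are $2^k$ equally spaced points on a circle of hyperbolic radius $k\log2+O(1)$. The set $Z=\bigcup Z_k$ is separated, and every point of $\mathbb D$ is within bounded distance of it.

Given $z$, let $a\in Z_k$ be a nearest point of $Z$, and let $z_a$ be the Möbius coordinate centered at $a$. For some $c>0$,
$$\log|b_j(z)|=\begin{cases}\log c_j+O(2^{j-k}),&j<k,\\ \log|z_a|+O(1),&j=k,\\ O(\exp(-c2^{j-k})),&j>k.\end{cases}$$
Define $F$ by $F'=\prod b_j$, and put $s_0=M+\sum\beta_j\log|b_j|$. Summing the estimates gives
$$|F'|/\rho\asymp e^{6\sqrt k}|z_a|,\qquad s_0=\beta_k\log|z_a|+e_a+O(\beta_k|z_a|),$$
where $e_a=M+(2\log2+o(1))e^{\sqrt k}$. Set
$$\epsilon_a=\exp(-e_a/\beta_k)=\exp\big(-(2\log2+o(1))\sqrt k\big).$$
We fix $M$ so large that all the $\epsilon_a$ are small.

**The surface.** Near $a$, choose a coordinate $\zeta$, uniformly comparable to $z_a$, in which $F-F(a)=\kappa\zeta^2$ with $\kappa>0$. Then $\kappa\asymp e^{6\sqrt k}$. Let $K_a$ be the slit $\{-t\le\zeta\le t\}$ whose logarithmic capacity in the coordinate $z_a$ is $\epsilon_a$; thus $t\asymp\epsilon_a$. Let $X$ be the double of $Y=\mathbb D-\bigcup K_a$ across the slits, and let $\iota$ be its reflection.

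On the neck at $a$, write $\zeta=t(\eta+\eta^{-1})/2$, so that $\iota(\eta)=1/\bar\eta$. There
$$\operatorname{Re}F=\text{const}+\tfrac14\kappa t^2\operatorname{Re}(\eta^2+\eta^{-2}).$$
Hence $\operatorname{Re}F$ extends to an even harmonic function $U$ on $X$. Its critical points are the points $\eta^4=1$. They are nondegenerate and fixed by $\iota$.

Let $G(z,a)=-\log|z_a|$ be the Green function of $\mathbb D$. Let $G_a$ be the Green potential of the logarithmic equilibrium measure of $K_a$, taken in the coordinate $z_a$. Put
$$s_1=s_0+\sum_k\beta_k\sum_{a\in Z_k}\big(G(\cdot,a)-G_a\big).$$
Off a fixed disk about $a$, Harnack's inequality gives $|G(\cdot,a)-G_a|=O(\epsilon_a)G(\cdot,a)$. The sum of $G(z,a)$ over the $a\in Z_k$ not near $z$ is uniformly bounded. Also $\sum_k\beta_k\max_{Z_k}\epsilon_a<\infty$, because $2\log2>1$.

Thus $s_1$ is continuous on $\mathbb D$, harmonic on $Y$, and $O(e^{\sqrt k})$. It is unbounded, but by the choice of capacities it is bounded on the union of the slits. Subtract a bounded harmonic function on $Y$ with the same values on the slits, and reflect. We obtain a nonzero odd harmonic function $s=O(e^{\sqrt k})$ on $X$.

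**Equality of the laminations.** Give $X$ an $\iota$-invariant conformal metric of bounded geometry that is $|d\eta/\eta|$ on the necks and is comparable to $\rho|dz|$ elsewhere. In this metric the derivatives of $s$ are $O(e^{\sqrt k})$. By contrast,
$$|dU|\gtrsim e^{2\sqrt k}\min(1,\text{distance to the critical points}),$$
because $\kappa t^2\gtrsim e^{2\sqrt k}$. So there is $\theta_0>0$ with the following property. For $|\theta|\le\theta_0$, the function $U_\theta=U+\theta s$ has one nondegenerate critical point near each critical point $p$ of $U$, and no others. The corresponding critical value $v_p(\theta)$ is even in $\theta$, since $U_\theta\circ\iota=U_{-\theta}$.

We now apply Moser's isotopy argument. Take uniform cutoff functions $\chi_p$ equal to $1$ near $p$, and put
$$\hat U_\theta=U_\theta+\sum_p\big(v_p(\theta_0)-v_p(\theta)\big)\chi_p.$$
For small $\theta_0$, this function has the same critical points as $U_\theta$, and its critical values do not depend on $\theta$. So $\partial_\theta\hat U_\theta$ vanishes at the critical points. By nondegeneracy and the bounds above,
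$$\partial_\theta\hat U_\theta=-d\hat U_\theta(\mathcal V_\theta)$$
for smooth, uniformly bounded vector fields $\mathcal V_\theta$. Their flow gives a diffeomorphism $\Psi$ with $U_{\theta_0}\circ\Psi=U_{-\theta_0}$.

By the Schwarz lemma, the hyperbolic metric of $X$ is at most a constant times our metric. So a lift of $\Psi$ moves points a bounded hyperbolic distance. Put $\Phi_\pm=(2\partial U_{\pm\theta_0})^2$. These differentials are distinct, since neither $U$ nor $s$ is constant. The lift of $\Psi$ matches their trajectories, preserving transverse measure and endpoints.

**Growth.** A quasiconformal map supported near the points of $Z$ straightens each slit to a geodesic segment. Doubling gives a quasiconformal map $X\to X'$, which is a quasi-isometry of the hyperbolic metrics. On $X'$, the metric induced from $\mathbb D$ has curvature $-1$, with cone angle $4\pi$ at the tips of the slits. By Ahlfors' lemma it is at most the hyperbolic metric of $X'$. Therefore $k=O(r+1)$ on $X$.

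Since $|U_{\pm\theta_0}|=O(e^{7\sqrt k})$, inequality (2) gives $\lambda_{\Phi_\pm}=O(e^{C\sqrt r})$. By Theorem 1(a), both differentials realize laminations, with $m=O(e^{C\sqrt r})$. By the preceding step, these laminations are equal. ∎

## §5 Appendix: Proof of Theorem 2

Put $x$ at the center $0$ of the disk, and write $u_B$ for $u_B\circ f$. For a half-plane $H$ not containing $0$, put $[u]_H=\int u\,d\omega_0^H$. If $H'\subset H$ and $u$ is tame off $H'$, then $u(0)\le[u]_H\le[u]_{H'}$.

### 5.1 Competition between disjoint supports

**Lemma 3.** *There is an absolute constant $L\ge2$ with the following property. Let $H''\subset H'\subset H$ be half-planes not containing $0$, with consecutive boundaries at distance at least $L$. Then there is a probability measure $\nu$ on $\partial H\cup\partial H'$ such that, for every $u$ tame off $H''$, with $p=\nu\{u>0\}$,*
$$[u]_H\le p\,[u]_{H''},\qquad\text{and}\qquad [u]_H\le\tfrac34p\,[u]_{H''}\ \text{ if }p\le\tfrac12.$$

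*Proof.* Identify $\mathbb D-H'$ with the unit half-disk, and $\mathbb D-H$ with a concentric half-disk of radius at most $e^{-L}$. Let $P\ge u$ be the Poisson integral of $u|_{\partial H'}$. Let $\nu_1$ be the probability measure on $\partial H$ proportional to $\operatorname{Im}y\,d\omega_0^H(y)$. By (3), if $L$ is large then
$$P\,d\omega_0^H=[u]_{H'}\,g\,d\nu_1,\qquad\text{where }\ \tfrac56\le g\le\tfrac65,\quad\int g\,d\nu_1=1.$$
Put $p_1=\nu_1\{u>0\}$. Integrating over $\{u>0\}$ gives
$$[u]_H\le\min\big(\tfrac65p_1,\ 1-\tfrac56(1-p_1)\big)\,[u]_{H'}.$$
The minimum is at most $\sqrt{p_1}$: use the first term if $\sqrt{p_1}\le5/6$, and the second otherwise.

Repeat this for $H''\subset H'$ to obtain $\nu_2$ and $p_2$, and let $\nu=(\nu_1+\nu_2)/2$. The product of the two factors is at most $\sqrt{p_1p_2}\le p$. It is also at most $\frac{36}{25}p^2$, which is at most $\frac34p$ when $p\le\frac12$. ∎

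### 5.2 Generations of branches

Call a branch *outer* if it does not contain $\pi(0)$. For generic $\sigma\neq\pi(0)$, let $I_\sigma$ be the arc of the outer branch at $\sigma$. Its length satisfies $|I_\sigma|\le4e^{-d(0,\ell_\sigma)}$. For an outer branch $B$, put
$$\mathcal N(B)=\sup\int|I_\sigma|\,d\sigma,$$
the supremum being over segments that start at the base and run into $B$. The integral along any segment issuing from $\pi(0)$ is at most $4N(0)$, so $\mathcal N(B)\le4N(0)$.

Let $\Lambda=e^{5L}$ and $\delta_k=\Lambda^{-k-1}$ for $k\ge0$. The branches of *generation $k$* are the maximal outer branches with $|I_B|\le\delta_k$. They are pairwise disjoint, and every outer branch with $|I_B|\le\delta_k$ lies in one of them. The *children* of a branch of generation $k$ are the branches of generation $k+1$ contained in it. A branch may be its own child.

For $B$ of generation $k$ and $0\le j\le4$, let $H^j$ be the half-plane whose arc is concentric with $I_B$ and has length $e^{(j+1)L}\delta_k$. These half-planes have the following properties:

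- consecutive boundaries are at distance at least $L$;
- $H^0$ contains the $1$-neighborhood of $H_B$, so $u_{B'}$ is tame off $H^0$ for every branch $B'\subset B$;
- $H^0$ contains the half-plane $H^4$ of every child.

Define
$$A_k(B)=[u_B]_{H^4},\qquad E_k=\sup_B\big(A_k(B)-K\mathcal N(B)\big)_+,$$
where $K$ is an absolute constant chosen below. On $\partial H^4$ we have $u_B\le d(f,\pi)=o(e^r)$. So (4) gives $E_k\to0$. We will show that $E_k\le E_{k+1}$, and hence that $E_0=0$.

### 5.3 The inductive step

Fix $B$ of generation $k$, and abbreviate $\delta=\delta_k$, $\mathcal N=\mathcal N(B)$ and $E=E_{k+1}$. By (4), $[1]_{H^j}\le C_0\delta$ for an absolute constant $C_0$. Put $C_1=C_0\Lambda$.

Along a segment in $B$ that starts at the base and enters no child, $|I_\sigma|>\delta/\Lambda$. Such a segment has length at most $\Lambda\mathcal N/\delta$. Therefore
$$u_B\le\Lambda\mathcal N/\delta+\sum_{B'}u_{B'},$$
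the sum being over the children. Each child satisfies
$$[u_{B'}]_{H^0}\le A_{k+1}(B')\le K\mathcal N(B')+E\le K\mathcal N+E.$$
The sets $\{u_{B'}>0\}$ are disjoint, so Lemma 3 for $H^0\subset H^1\subset H^2$ gives
$$[u_B]_{H^2}\le(K+C_1)\mathcal N+E.\tag7$$

To remove the term $C_1\mathcal N$, let $\nu$ be the measure of Lemma 3 for $H^2\subset H^3\subset H^4$. Push it forward by $f$, and then by nearest-point projection to $\bar B$. The result has compact support, because $u_B$ tends to $0$ at the ends of the two geodesics. Choose $c\in\bar B$ minimizing the mean distance to this measure. Each component of $\bar B-c$ then has mass at most $1/2$.

If $c$ lies in a child $B_1$, let $S$ be the segment from the base of $B$ to the base of $B_1$. Then $B_1$ has mass $p_1\ge1/2$, and
$$\mathcal N(B_1)\le\mathcal N-\delta|S|/\Lambda.$$
If $c$ lies in no child, let $S$ be the segment from the base of $B$ to $c$. In that case $|S|\le\Lambda\mathcal N/\delta$.

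The components $B_j$ of $B-S$ are branches, and $u_B\le|S|+\sum_ju_{B_j}$. Apart from $B_1$ in the first case, they have masses $p_j\le1/2$. For these branches, Lemma 3 and (7) give
$$[u_{B_j}]_{H^4}\le\tfrac34p_j\big((K+C_1)\mathcal N+E\big).$$

Take $K=7C_1$. In the first case we also apply Lemma 3 to $u_{B_1}$, and obtain
$$A_k(B)\le C_0\delta|S|+p_1\Big(K\mathcal N-\frac{K\delta|S|}\Lambda+E\Big)+\tfrac34(1-p_1)\big((K+C_1)\mathcal N+E\big)\le K\mathcal N+E.$$
In the second case,
$$A_k(B)\le C_1\mathcal N+\tfrac34\big((K+C_1)\mathcal N+E\big)\le K\mathcal N+E.$$
Thus $E_k\le E_{k+1}$, as claimed.

### 5.4 Conclusion of the proof of Theorem 2

Let $T_k$ be the complement in $T$ of the branches of generation $k$. It is a closed subtree within distance $4N(0)/\delta_k$ of $\pi(0)$. Either $f(0)\in T_0$, or $f(0)$ lies in a branch $B$ of generation $0$. In the latter case,
$$u_B(0)\le A_0(B)\le K\mathcal N(B)\le4KN(0).$$
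In both cases $d(f(0),\pi(0))\le CN(0)$. The point $x$ was arbitrary, so this proves the estimate.

Finally, at most $2\pi/\delta_k$ pairwise disjoint outer branches meet $T_k$, since their arcs have disjoint interiors and lengths greater than $\delta_k$. Hence $T_k$ is a compact tree. The estimate just proved gives
$$d(f(0),T_k)\le\sup_BA_k(B)\le C\sup_B\,[N]_{H^4}.$$
The right side does not depend on $f$, and it tends to $0$ as $k\to\infty$. The possible values $f(0)$ thus form a totally bounded subset of the complete space $T$. ∎
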